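# Asymptotically sharp bounds for regular maps and hyperplane equipartitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least $N$ admitting a $k$-regular map $\mathbb R^d\to\mathbb R^N$ is $(1+o(1))dk$ as $d,k\to\infty$. We also prove that Ramos's conjecture on hyperplane equipartitions holds asymptotically for every fixed number of hyperplanes. Both results come from a Borsuk–Ulam method in which the relevant integer need not be odd: it is enough that its 2-adic valuation be small.

## 1. Results

### Regular maps

A continuous map $\mathbb R^d\to\mathbb R^N$ is *$k$-regular* if it sends any $k$ distinct points to linearly independent vectors. The problem of finding the least such $N=N(d,k)$ goes back to Borsuk. Let $\alpha(k)$ be the number of ones in the binary expansion of $k$.

Boltyanskii, Ryshkov and Shashkin [BRS] proved $N(d,2n)\ge (d+1)n$. Cohen and Handel [CH] for $d=2$, and Chisholm [Ch] for $d$ a power of two, proved
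$$N(d,k)\ge d(k-\alpha(k))+\alpha(k).$$
This was claimed for all $d$ in [BLZ]. Blagojević, Cohen, Crabb, Lück and Ziegler withdrew the claim. Their replacement [BCCLZ, §6.3], for $d=2^t+e$ with $0\le e<2^t$, is
$$N(d,k)\ge (2^t-1)(k-\alpha(k))+e\,\alpha(\lfloor k/2\rfloor)+k .$$
The best general upper bound is $N(d,k)\le(d+1)(k-1)$ for $k\ge2$, due to Buczyński, Januszkiewicz, Jelisiejew and Michałek [BJJM]. These bounds leave a factor of up to two.

Two related problems have the same gap.

- A smooth embedding $\mathbb R^d\to\mathbb R^N$ is *$n$-skew* if its affine tangent spaces at any $n$ distinct points are affinely independent. One exists for $N=(2d+1)n$ [Sto]. When $d+1$ is a power of two, the lower bound of [BCCLZ] is the trivial $(d+1)n-1$.
- The space of $n$-point subsets of $\mathbb R^d$ injects continuously into $\mathbb R^{2nd+1}$. The elementary lower bound is $nd$, and Stiefel–Whitney classes add nothing when $d$ is a power of two. This question also arises for permutation-invariant neural networks; see [SNS, §2].

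**Theorem 1.** *There is a sequence $\varepsilon_d\to0$ such that the following hold for all $d,k,n\ge1$.*

(a) $N(d,k)\ge(1-\varepsilon_d)(k-\alpha(k))\,d$.

(b) *If there is an $n$-skew embedding $\mathbb R^d\to\mathbb R^N$, or a continuous injection from the space of $n$-point subsets of $\mathbb R^d$ into $\mathbb R^N$, then $N\ge(1-\varepsilon_d)(2n-\alpha(n))\,d$.*

So the withdrawn bound holds to first order, uniformly in $k$, and
$$N(d,k)\sim dk\qquad\text{as }\min(d,k)\to\infty .$$
If $k\ge2$ is a power of two, then $N(d,k)\sim(k-1)d$ as $d\to\infty$. Both least dimensions in (b) are asymptotic to $2nd$ as $\min(d,n)\to\infty$.

### Hyperplane equipartitions

A *mass* is a Borel probability measure that vanishes on hyperplanes. The Grünbaum–Hadwiger–Ramos problem asks for the least $d=\Delta(j,k)$ such that, for any $j$ masses on $\mathbb R^d$, some $k$ hyperplanes cut each mass into $2^k$ equal parts. The best general bounds have been
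$$\frac{2^k-1}{k}\,j\ \le\ \Delta(j,k)\ \le\ j+(2^{k-1}-1)2^{\lfloor\log_2j\rfloor},$$
due to Ramos [Ra] and to Mani-Levitska, Vrećica and Živaljević [MVZ]; see [BFHZ]. Their ratio exceeds $k/4$. Ramos conjectured that the lower bound, rounded up, is exact. Soberón [So] recently disproved this, and Frick [Fr] gave counterexamples with two hyperplanes. The conjectured leading term is nevertheless correct.

**Theorem 2.** *For every fixed $k$,*
$$\Delta(j,k)=\frac{2^k-1}{k}\,j+O_k\big(j^{1-1/(k+2)}\big).$$

This is a special case of a general Borsuk–Ulam theorem. Let $(\mathbb Z/2)^k$ act on a product of $k$ spheres by the antipodal maps, and identify its characters with subsets of $\{1,\dots,k\}$. For a real representation $W$, let $W_I$ be the sum of the isotypic components of the characters $\chi\subseteq I$.

**Theorem 3.** *For every $k$ there is a constant $C_k$ with the following property. Let $W$ have dimension $N$, and let $d_1,\dots,d_k\ge0$ be integers with*
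$$\dim W_I\le\sum_{i\in I}d_i\qquad\text{for all }I\subseteq\{1,\dots,k\}.\tag{1}$$
*If $d_i'\ge d_i+C_kN^{1-1/(k+2)}$ for all $i$, then every equivariant map $\prod_i S^{d_i'}\to W$ has a zero.*

If (1) fails for some $I$, general position gives an equivariant map $\prod_{i\in I}S^{d_i}\to W_I$ without zeros. So Theorem 3 is sharp up to the error term.

All these results are asymptotic. We do not determine exact values, nor the growth constant of $N(d,k)$ for fixed $d$.

### Method

The classical method requires a coefficient of an integer polynomial to be odd. We place the obstruction in a ring in which $2$ is itself an Euler class, up to a unit (§2). A factor of $2$ in the coefficient then costs only a few dimensions (§3). The valuation of the coefficient is bounded by Kummer's theorem for Theorem 1 (§6), and by the de Rham–Witt complex for Theorem 3 (§4).

The use of complex-oriented cohomology here descends from the nonimmersion theorems for projective spaces of Astey [As] and Davis [Da]. For level structures in Morava $E$-theory see [GS]. Proposition 6 is a quantitative 2-adic relative of the Duistermaat–van der Kallen theorem [DK], and its proof twists logarithmic complexes in the manner of Esnault and Viehweg [EV]. Section 6 adapts Hưng's epicycle configurations [BCCLZ, §2] and the constraint method of [BFZ].

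## 2. An obstruction in Drinfeld's ring

Let $G=(\mathbb Z/2)^M$. Write its character group $\Gamma$ additively, with basis $\chi_1,\dots,\chi_M$. Let $E$ be the Morava $E$-theory of a height $M$ formal group over $\mathbb F_2$. It is an even periodic $E_\infty$-ring [GH], with $\pi_0E=\mathbb Z_2[[u_1,\dots,u_{M-1}]]$ and formal group law $\mathcal F$.

Let $D$ be the ring of Drinfeld level-2 structures on $\mathcal F$. We use these facts ([Dr, Prop. 4.3]; see also [Str]).

- $D$ is finite over $\pi_0E$. It is a complete regular local ring of dimension $M$, with maximal ideal $\mathfrak m$ and residue field $\mathbb F_2$.
- There is a homomorphism $\chi\mapsto y_\chi$ from $\Gamma$ to $(\mathfrak m,+_{\mathcal F})$, and the $y_{\chi_i}$ generate $\mathfrak m$.
- The series $[2]_{\mathcal F}(z)$ is a unit multiple of $\prod_\chi(z-y_\chi)$.

Write $\operatorname{ord}$ for the $\mathfrak m$-adic order and $\operatorname{in}$ for the initial form in $\operatorname{gr}D=\mathbb F_2[Y_1,\dots,Y_M]$. The forms $\operatorname{in}(y_\chi)$ with $\chi\ne0$ are all the nonzero linear forms. Let $\phi$ be their product. Comparing coefficients of $z$ in the last fact gives
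$$\operatorname{in}(2)=\phi,\qquad \operatorname{ord}(2)=2^M-1.$$
For a complex representation $U$ of $G$, put $e(U)=\prod y_\chi$, the product over its characters with multiplicity. Let $S(U)$ be its unit sphere.

**Proposition 4.** *Let $U_1,\dots,U_M,W$ be complex representations such that $e(U_1),\dots,e(U_M)$ is a regular sequence in $D$. If there is a $G$-map $\prod_i S(U_i)\to S(W)$, then $e(W)\in(e(U_1),\dots,e(U_M))$.*

*Proof.* Extend all the representations to the torus $T=(S^1)^M\supset G$. For a $T$-space $X$, put $C(X)=F((X_{hT})_+,E)$. This is a module over the even $E_\infty$-ring $R=C(\mathrm{pt})$.

The ring $\pi_0R=\pi_0E[[c_1,\dots,c_M]]$ surjects onto $D$ by $c_i\mapsto y_{\chi_i}$, and the Euler class of $U$ maps to $e(U)$. Both rings are regular local. Hence the preimage $J$ of $(e(U_1),\dots,e(U_M))$ is generated by a regular sequence $r_1,\dots,r_{2M}$.

Let $\mathcal Q$ be the smash product over $R$ of the modules $R/r_i$. Then $\pi_0\mathcal Q=\pi_0R/J$. Since $\pi_1(R/r_i)=0$, the restriction $[R/r_i,R/r_i]_R\to\pi_0(R/r_i)$ is injective. So $r_i$ acts null-homotopically on $R/r_i$, and every element of $J$ acts null-homotopically on $\mathcal Q$.

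By the Thom isomorphism, $C(X\times S(U))$ is the cofibre of multiplication by the Euler class of $U$ on $C(X)$. If that class lies in $J$, every module map $C(X)\to\mathcal Q$ therefore extends to $C(X\times S(U))$.

The space $T/G$ is a product of representation circles with Euler classes $[2]_{\mathcal F}(c_i)\in J$. So $R\to\mathcal Q$ factors through $C(X)$ for $X=T/G\times\prod S(U_i)$. The given map induces a $T$-map $X\to S(W)$. The Euler class of $W$ thus vanishes in $\pi_0C(X)$, and so lies in $J$. ∎

## 3. From integer polynomials to $D$

We use a standard fact. If the initial forms of $M$ elements of $\mathfrak m$ are a regular sequence, then so are the elements. Moreover, those initial forms generate all initial forms of the ideal generated by the elements.

Fix $z_1,\dots,z_l,t_1,\dots,t_{M-l}\in\mathfrak m$ whose initial forms are a regular sequence. Fix an integer $\kappa\ge1$ dividing every $\operatorname{ord}z_i$. Grade $\mathbb Z[Z_1,\dots,Z_l]$ by $\deg Z_i=\operatorname{ord}(z_i)/\kappa$. A homogeneous polynomial $F$ *models* $f\in D$ if
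$$\operatorname{ord}(f-F(z))\ge\kappa(\deg F+1).$$

**Proposition 5.** *Let $F,H_1,\dots,H_l$ model $f,h_1,\dots,h_l$, where the $H_i$ are a regular sequence modulo $2$. Suppose that for some $c\ge0$,*
$$F^{2^c}\notin\big(2^{c+1},H_1^{2^c},\dots,H_l^{2^c}\big).\tag{2}$$
*Let $q$ be a power of two with $\kappa q>c(2^M-1)$, and put $Q=2^cq$. Let $0\ne\theta\in D$ satisfy*
$$\operatorname{in}(\theta)\,\phi^c\notin\big(\operatorname{in}(z_i)^q,\ \operatorname{in}(t_j)\big)_{i,j}.\tag{3}$$
*Then $h_1^Q,\dots,h_l^Q,t_1,\dots,t_{M-l}$ is a regular sequence, and the ideal it generates does not contain $\theta f^Q$.*

*Proof.* Let $\nu$ be maximal with $F^{2^c}\in(2^\nu,H_1^{2^c},\dots,H_l^{2^c})$. By (2), $\nu\le c$. Write, with homogeneous terms,
$$F^{2^c}=2^\nu P+\sum_i B_iH_i^{2^c}.$$
By maximality, $P\notin(2,H_1^{2^c},\dots,H_l^{2^c})$.

Put $z^q=(z_1^q,\dots,z_l^q)$ and $r=f-F(z)$. Then
$$f^q=F(z^q)+r^q+2w,\qquad\operatorname{ord}w\ge\kappa q\deg F.$$
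Raise this to the power $2^c$. Since $2^{c+1}$ divides $2^i\binom{2^c}{i}$ for $i\ge1$, we get
$$f^Q-F(z^q)^{2^c}\in 2^{c+1}\mathfrak m^{\kappa Q\deg F}+\mathfrak m^{\kappa Q\deg F+\kappa q}.$$
This difference has order greater than $\kappa Q\deg F+c\operatorname{ord}(2)$. The corresponding estimate holds for each $h_i$. It follows that
$$\operatorname{in}\Big(f^Q-\sum_i B_i(z^q)h_i^Q\Big)=\phi^\nu\,\bar P(\operatorname{in}(z)^q),$$
where the bar denotes reduction modulo $2$.

The ring $\operatorname{gr}D$ is free over its polynomial subring $S=\mathbb F_2[\operatorname{in}(z_i)^q,\operatorname{in}(t_j)]$. The elements $\operatorname{in}(h_i^Q)=\bar H_i(\operatorname{in}(z)^q)^{2^c}$ and $\operatorname{in}(t_j)$ form a regular sequence in $S$. This proves the first assertion.

The ideal $\mathfrak a\subset S$ they generate does not contain $\bar P(\operatorname{in}(z)^q)$. So the homogeneous ideal $\big(\mathfrak a:\bar P(\operatorname{in}(z)^q)\big)$ lies in the ideal of the variables of $S$. Colon ideals commute with the flat extension to $\operatorname{gr}D$. Hence $\theta f^Q\in(h_i^Q,t_j)$ would put $\operatorname{in}(\theta)\phi^\nu$ in the ideal in (3), a contradiction. ∎

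## 4. Coefficients of products of linear forms

For $\emptyset\ne\chi\subseteq\{1,\dots,k\}$, put $\ell_\chi=\sum_{i\in\chi}Y_i\in\mathbb Z[Y_1,\dots,Y_k]$.

**Proposition 6.** *For each $k\ge2$ there is an integer $C\ge1$ with the following property. Let $F=\prod\ell_\chi^{a_\chi}$ with $a_\chi\ge0$, and suppose that the monomial $Y^m$ occurs in $F$. Then for some $0\le c\le k\log_2(\deg F+C)$,*
$$F^{2^c}\notin\big(2^{c+1},\,Y_1^{2^c(m_1+C)},\dots,Y_k^{2^c(m_k+C)}\big).$$

We will show that $2^c$ times the invariant form of the torus is cohomologous to $F/Y^m$ times a form with bounded poles. Taking constant terms then gives the proposition.

### 4.1 The compactification

Put $n=k-1$. Identify $\Gamma$ with the space of linear forms in $Y_1,\dots,Y_k$ over $\mathbb F_2$, and let $U=\{\phi\ne0\}\subset\mathbb P^n_{\mathbb F_2}$. Blowing up the $\mathbb F_2$-rational linear subspaces in order of increasing dimension gives the wonderful compactification $\pi:X\to\mathbb P^n$ [DP].

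The boundary $Z=X\setminus U$ has one component $Z_A$ for each subspace $0\ne A\subsetneq\Gamma$. A linear form vanishes along $Z_A$ to order one if it belongs to $A$, and to order zero otherwise. Write $Z_A^\circ$ for the part of $Z_A$ that lies on no other component.

Each ordered basis $b_0,\dots,b_n$ of $\Gamma$ gives a chart $\operatorname{Spec}\mathbb F_2[t_1,\dots,t_n][1/g]$, with $t_i=b_i/b_{i-1}$ and a suitable polynomial $g$. In this chart $Z=\{t_1\cdots t_n=0\}$. These charts cover $X$.

### 4.2 The de Rham–Witt complex

For a smooth $\mathbb F_2$-variety $V$, let $\mathcal W_V^\bullet=W_{c+1}\Omega_V^\bullet$. We use three facts from Illusie [Il, Chapter I].

**(W1)** $\mathcal W_V^\bullet$ is a functorial sheaf of differential graded $\mathbb Z/2^{c+1}$-algebras. It vanishes above degree $\dim V$, and $\mathcal W_V^0=W_{c+1}\mathcal O_V$. Its terms are quasi-coherent: localizing at $g$ inverts the Teichmüller lift $[g]$. This localization commutes with cohomology, because $d([g]^{2^{c+1}})=0$.

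**(W2)** ([Il, I.2]) The complex of $\mathbb F_2[t_1^{\pm1},\dots,t_n^{\pm1}]$ is graded by weights:
$$\mathcal E=\bigoplus_{w\in2^{-c}\mathbb Z^n}\mathcal E_w.$$
For integral $w$, $\mathcal E_w$ is $[t]^w$ times the exterior algebra over $\mathbb Z/2^{c+1}$ on the $d\log[t_i]$. It is a Koszul complex, so its cohomology is killed by each $w_i$. For nonintegral $w$, $\mathcal E_w$ is acyclic.

If a variable $t_i$ is not inverted, one gets the subalgebra in which $w_i\ge0$ and $d\log[t_i]$ does not occur when $w_i=0$. The kernel of restriction to $t_i=0$ is the part with $w_i>0$.

**(W3)** ([Il, I.3.9] and the Cartier isomorphism) Each $\mathcal W_V^i$ has a finite filtration with quotients $\mathrm{Fr}^r_*\mathcal G$, $r\ge0$, on which $[g]$ acts as $g$. Here $\mathcal G$ is one of the finitely many vector bundles $\Omega_V^j$ and $d\Omega_V^j\subset\mathrm{Fr}_*\Omega_V^{j+1}$. In particular, restriction to a dense open set is injective, and sections extend across subsets of codimension at least two.

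### 4.3 Proof of Proposition 6

**Step 1: choices.** Choose an effective divisor $H$ with support $Z$ such that $\mathcal G(jH)$ has no higher cohomology, for every $j\ge1$ and every $\mathcal G$ in (W3) for $X$. To find it, take an ample divisor supported on $Z$, which exists because $\operatorname{Pic}U=0$. Add a large multiple of $\pi^*\{\phi=0\}$, and then take a large multiple and apply Serre vanishing.

If $h$ is a local equation of $H$, then by (W3) the sheaves $\mathcal W_X^i(jH)=[h]^{-j}\mathcal W_X^i$ have no higher cohomology for $j\ge1$. This holds for every $c$.

Choose $B$ with $B\,\pi^*\{\phi=0\}\ge kH$, and put $C=2^kB$. These constants depend only on $k$. Let $Y^u$ be a monomial occurring in $\prod\ell_\chi$, and set
$$f=\frac{\bar F}{Y^m}\Big(\frac{\phi}{Y^u}\Big)^B,\qquad\lambda=\lfloor\log_2(\deg F+C)\rfloor,\qquad c=k\lambda .$$
The function $f$ is a unit on $U$. Let $Z_+$ be its divisor of zeros on $X$. The multiplicities of $Z_+$ are at most $\deg F+C$.

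*If $A$ is spanned by variables, then $Z_A$ is not a component of $Z_+$.* Indeed, each linear factor belonging to $A$ contributes one of those variables to every monomial of the integer product.

**Step 2: four complexes.** We define subcomplexes of the direct image of $\mathcal W_U^\bullet$ on $X$.

- $\mathcal L$ is generated as an algebra over $\mathcal W_X^\bullet$ by the forms $d\log[t]$, where $t$ is a local equation of a component of $Z$.
- $\mathcal K\subset\mathcal L$ consists of the forms that, for each component $Z_A$ of $Z_+$, are regular along $Z_A^\circ$ and restrict to zero there.
- $\mathcal L_+=[t_+]\mathcal L$, where $t_+$ is a local equation of $Z_+$.
- $\mathcal P^i=[f]\,\mathcal W_X^i((i+1)H)$.

On a chart, let $\mu_i$ be the multiplicity of $\{t_i=0\}$ in $Z_+$. By (W1) and (W2), the complexes $\mathcal L$, $\mathcal K$ and $\mathcal L_+$ are the localizations at $[g]$ of the sums of the $\mathcal E_w$ over the respective sets
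$$\{w\ge0\},\qquad\{w\ge0:\ w_i>0\text{ whenever }\mu_i>0\},\qquad\{w\ge\mu\}.$$
Every weight occurring in $\mathcal K/\mathcal L_+$ has $0<w_i<\mu_i$ for some $i$. So the cohomology sheaves of this quotient are killed by $2^\lambda$. The hypercohomology spectral sequence has $n+1=k$ terms in total degree $n$. Hence
$$2^c\,\mathbb H^n(X,\mathcal K/\mathcal L_+)=0.\tag{4}$$

Since $\mathcal L^i\subset\mathcal W_X^i(H)$, the Leibniz rule shows that $\mathcal P$ is a complex. Also $\mathcal L_+\subset[f]\mathcal L\subset\mathcal P$.

**Step 3: the form $\omega=\bigwedge_{i<k}d\log[Y_i/Y_k]$ lies in $\mathcal K$.** It lies in $\mathcal L$. Let $Z_A$ be a component of $Z_+$, and put $I=\{i:Y_i\in A\}$. By Step 1, $|I|<\dim A$. Choose $l\notin I$ and put
$$\beta=\bigwedge_{i\notin I,\ i\ne l}d\log[Y_i/Y_l].$$
This form has degree $k-1-|I|$ and is regular along $Z_A^\circ$. Its restriction to $Z_A^\circ$ is pulled back from an open subset of the linear space $\{A=0\}\subset\mathbb P^n$. That space has dimension $k-1-\dim A<\deg\beta$, so the restriction is zero.

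Now $\omega$ is the product of $\beta$ and a section of $\mathcal L$. The weights with $w_i>0$ form an ideal among those with $w_i\ge0$, which proves the claim.

**Step 4: an identity on $U$.** The form $\omega$ is closed, so it defines a class in $\mathbb H^n(X,\mathcal K)$. By (4), $2^c$ times this class lifts to $\mathbb H^n(X,\mathcal L_+)$. Map the lift to $\mathbb H^n(X,\mathcal P)$. The terms of $\mathcal P$ have no higher cohomology, so the image is represented by a global section of $\mathcal P^n$. Restricting to the affine variety $U$ gives
$$2^c\omega=[f]\,\eta+d\xi,\qquad\eta\in H^0(X,\mathcal W_X^n(kH)),\quad\xi\in\mathcal W^{n-1}(U).\tag{5}$$

**Step 5: constant terms.** Now let $\mathcal E$ be the complex of the torus $\{Y_1\cdots Y_k\ne0\}\subset\mathbb P^n$. Write its weights as vectors $w\in2^{-c}\mathbb Z^k$ with sum zero.

By the choice of $B$, the form $[\phi/Y_l^{2^k-1}]^B\eta$ is regular on $\pi^{-1}\{Y_l\ne0\}$. It is therefore regular on the affine space $\{Y_l\ne0\}$ outside codimension two, and hence everywhere on it by (W3). Using this for every $l$, we see from (W2) that
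$$\eta'=[\phi/Y^u]^B\eta$$
belongs to $\mathcal E$, and that all its weights satisfy $w\ge-Bu$.

Choose a real linear function that is injective on the weight lattice. Let $\widehat{\mathcal E}$ be the differential graded algebra of formal sums having only finitely many weights below each bound. Modulo a nilpotent ideal, $\widehat{\mathcal E}^0$ is a field of Laurent series over $\mathbb F_2$. So $[\phi/Y^u]$ is invertible in it, and $\mathcal E\to\widehat{\mathcal E}$ extends to $\mathcal W^\bullet(U)$.

Exact forms in $\widehat{\mathcal E}$ have no component of weight zero. By (5), the weight-zero component of $[\bar F/Y^m]\,\eta'$ is $2^c\omega\ne0$. Hence $[\bar F/Y^m]$ has a nonzero component of some weight $w\le Bu$.

Finally, consider the ghost map
$$(g_0,\dots,g_c)\longmapsto\sum_i2^i\tilde g_i^{\,2^{c-i}}\pmod{2^{c+1}},$$
where the $\tilde g_i$ are integral lifts. It embeds $\mathcal E^0$ in the Laurent polynomials over $\mathbb Z/2^{c+1}$, multiplies weights by $2^c$, and sends $[\bar F/Y^m]$ to $(F/Y^m)^{2^c}$. So $F^{2^c}$ has a coefficient that is nonzero modulo $2^{c+1}$ at an exponent $\le2^c(m+Bu)$. Since $Bu_i<C$, the proposition follows. ∎

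## 5. Proofs of Theorems 3 and 2

*Proof of Theorem 3.* The case $k=1$ is the Borsuk–Ulam theorem, so let $k\ge2$. By (1), $W$ has no trivial summand, so its mod 2 Euler class is nonzero on $(\mathbb RP^N)^k$. After enlarging $C_k$, we may therefore assume that $N$ is large.

Decompose $W$ into characters. By (1) and Hall's theorem, we can assign to each summand $\chi$ an index $i\in\chi$, using each $i$ at most $d_i$ times. Let $n_{\chi i}$ be the number of copies of $\chi$ assigned to $i$.

Put $\tau=1/(k+2)$, and choose a power of two $Q$ with $N^{1-\tau}\le Q<2N^{1-\tau}$. Define
$$a_\chi=\sum_i\Big\lceil\frac{n_{\chi i}}{2Q}\Big\rceil,\qquad m_i=\sum_\chi\Big\lceil\frac{n_{\chi i}}{2Q}\Big\rceil,\qquad F=\prod_\chi\ell_\chi^{a_\chi}.$$
Then $Y^m$ occurs in $F$, and $\deg F\le N^\tau/2+k2^k$. For large $N$, Proposition 6 gives $c$ with $2^c\le N^{k\tau}$. Thus
$$q=Q/2^c\ge N^\tau>c(2^k-1).$$

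Apply Proposition 5 with $M=l=k$, $\kappa=1$, $z_i=y_{\chi_i}$ and $\theta=1$. Take $f=\prod y_\chi^{a_\chi}$, $H_i=Y_i^{m_i+C}$ and $h_i=y_{\chi_i}^{m_i+C}$. Condition (3) holds because $\deg\phi^c<q$. By Proposition 4, there is no equivariant map
$$\prod_i S\big(\mathbb C_{\chi_i}^{\,Q(m_i+C)}\big)\longrightarrow S\Big(\bigoplus_\chi\mathbb C_\chi^{\,Qa_\chi}\Big).$$
The representation on the right contains $W$. The $i$-th sphere on the left has dimension less than $d_i+2Q(2^k+C)$. ∎

*Proof of Theorem 2.* Let $\mu_1,\dots,\mu_j$ be masses on $\mathbb R^d$. For $(v_1,\dots,v_k)\in(S^d)^k$, consider the numbers
$$\int\prod_{i\in\chi}\operatorname{sgn}\langle v_i,(x,1)\rangle\,d\mu_l(x)\qquad(\chi\ne\emptyset,\ 1\le l\le j).$$
They are continuous in the $v_i$ by dominated convergence. They define an equivariant map to the sum $W$ of $j$ copies of each nontrivial character. By Fourier inversion on $(\mathbb Z/2)^k$, a zero of this map is an equipartition.

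We have $\dim W_I=j(2^{|I|}-1)$, and $(2^s-1)/s$ increases with $s$. So (1) holds with $d_i=\lceil j(2^k-1)/k\rceil$. Theorem 3 gives the upper bound, and the lower bound is Ramos's. ∎

## 6. Proof of Theorem 1

Let $\operatorname{Conf}_n(\mathbb R^d)$ be the ordered configuration space. Let $\iota(d,n)$ be the least $N$ for which there is a continuous map
$$\Phi:\operatorname{Conf}_n(\mathbb R^d)\times\big((\mathbb R^d)^n\setminus0\big)\longrightarrow\mathbb R^N\setminus0$$
that is invariant under simultaneous permutations and odd in the second variable. This number is nondecreasing in $d$. It is also nondecreasing in $n$: confine the points to a ball, and add fixed points outside the ball carrying zero vectors.

**Proposition 7.** *Given $n_0\ge1$ and $\varepsilon>0$, there is $d_0$ such that for all $d\ge d_0$ and all $a\ge0$,*
$$\iota(d,2^an_0)\ge2^a\big(2n_0-\alpha(n_0)-\varepsilon\big)d.$$

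*Proof.* Write $n_0=\sum_{i=1}^r2^{m_i}$ with $r=\alpha(n_0)$, and put $\rho=\sum m_i$. Fix an integer $\delta\ge2$, and put $K=(2n_0-r)(\delta-1)$.

**Step 1: an integer computation.** Take a variable $X$ of degree $1$, and variables $V_{ij}$ of degree $2^{j-1}$ for $1\le j\le m_i$. Define
$$X_{i0}=X,\qquad X_{ij}=X_{i,j-1}(X_{i,j-1}-V_{ij}),$$
$$F=X^K,\qquad H_0=\prod_iX_{i,m_i}^\delta,\qquad H_{ij}=V_{ij}^\delta.$$
Since $H_0$ is monic in $X$, the $H$'s form a regular sequence modulo $2$. We claim that (2) holds for some $c$.

In $\mathbb Z[V]((X^{-1}))$ we have
$$X_{ij}^{-L}=\sum_{s\ge0}\binom{L+s-1}{s}V_{ij}^s\,X_{i,j-1}^{-2L-s}.$$
Put $L_{i,m_i}=\delta$ and $L_{i,j-1}=2L_{ij}+\delta-1$. Iterating the expansion shows that $(F/H_0)^{2^c}$ contains the term
$$X^{-2^cn_0}\prod_{i,j}\binom{2^c(L_{ij}+\delta-1)-1}{2^c(\delta-1)}V_{ij}^{2^c(\delta-1)}.$$
By Kummer's theorem, the 2-adic valuation of each binomial coefficient is the number of carries in $(L_{ij}-1)+(\delta-1)$. This does not depend on $c$.

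For large $c$, this negative power of $X$ therefore survives modulo $2^{c+1}$ and the $H_{ij}^{2^c}$. If (2) failed, no negative power would survive. Fix such a $c$, and put $b=c+\rho+2$. Neither $c$ nor $b$ depends on $a$.

**Step 2: passage to $D$.** Let $M=a+\rho+1$. Give $\Gamma$ the ordered basis consisting of $\gamma_1,\dots,\gamma_a$, then the $\chi_{ij}$ in lexicographic order, then $\sigma$. Put
$$\Gamma_\nu=\langle\gamma_1,\dots,\gamma_\nu\rangle,\qquad A_{ij}=\Gamma_a+\langle\chi_{i1},\dots,\chi_{ij}\rangle .$$
For $\Sigma\subset\Gamma$, let $\mathbb C[\Sigma]$ be the span of the characters in $\Sigma$, viewed as functions on $G$ with the translation action. Write $e(\Sigma)=e(\mathbb C[\Sigma])$. Define
$$x=e(\sigma+\Gamma_a),\qquad x_{ij}=e(\sigma+A_{ij}),$$
$$v_{ij}=e(\chi_{ij}+A_{i,j-1}),\qquad t_\nu=e(\gamma_\nu+\Gamma_{\nu-1})^b,$$
$$\Theta=\mathbb C[\Gamma_a\setminus0]\oplus\bigoplus_{i,j}\mathbb C[A_{i,j-1}\setminus0],\qquad\theta=e(\Theta).$$
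We apply Proposition 5 with $\kappa=2^a$ and $z=(x,v_{ij})$.

Order monomials lexicographically, with later variables larger. The leading monomials of $\operatorname{in}(t_\nu)$, $\operatorname{in}(v_{ij})^q$ and $\operatorname{in}(x)^q$ are powers of distinct variables. So these polynomials form a regular sequence and a Gröbner basis. The exponent of the $\nu$-th variable is $b2^{\nu-1}$ for $\nu\le a$, and at least $2^aq$ for $\nu>a$.

The polynomial $\operatorname{in}(\theta)\phi^c$ divides $\phi^{b-1}$, whose leading monomial is $\prod_\nu Y_\nu^{(b-1)2^{\nu-1}}$. Hence (3) holds when $q\ge2^{\rho+1}b$. For such $q$ we also have $\kappa q>c(2^M-1)$.

For a subgroup $A\subset\Gamma$, Lubin's quotient theorem ([Lu]; see also [Str]) says that $\prod_{\chi\in A}(z+_{\mathcal F}y_\chi)$ is a homomorphism from $\mathcal F$ to a formal group law over $D$. Thus $e(\sigma+\chi_{ij}+A_{i,j-1})$ is a formal difference of $x_{i,j-1}$ and $v_{ij}$. This gives
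$$x_{ij}\equiv x_{i,j-1}(x_{i,j-1}-v_{ij})\pmod{(x_{i,j-1},v_{ij})^3}.$$
By induction, $X_{ij}$ models $x_{ij}$.

Let $Q\ge2^{c+\rho+1}b$ be a power of two, and put
$$\mathbf S_0=\prod_{\nu=1}^aS\big(\mathbb C[\gamma_\nu+\Gamma_{\nu-1}]^b\big),$$
$$\mathbf S=\mathbf S_0\times\prod_{i,j}S\big(\mathbb C[\chi_{ij}+A_{i,j-1}]^{Q\delta}\big)\times S\Big(\bigoplus_i\mathbb C[\sigma+A_{i,m_i}]^{Q\delta}\Big).$$
Propositions 5 and 4 show that
$$\text{every }G\text{-map }\ \mathbf S\to\Theta\oplus\mathbb C[\sigma+\Gamma_a]^{QK}\ \text{ has a zero.}\tag{6}$$

**Step 3: configurations.** Let $d=2Q\delta$, so that $d\ge4b$, and let $n=2^an_0$. We show that
$$\iota(d,n)>2^{a+1}(QK-b).\tag{7}$$
Suppose that $\Phi$ exists with $N\le2^{a+1}(QK-b)$. Identify $\mathbb R^d$ with $\mathbb C^{Q\delta}$. A point of $\mathbf S$ then consists of a point of $\mathbf S_0$ and functions $u_{ij},w_i:G\to\mathbb R^d$.

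The group $G_0=G/\Gamma_a^\perp$ has order $2^a$. It acts freely on $\mathbf S_0$, since an element first detected by $\gamma_\nu$ acts antipodally on the $\nu$-th sphere. Also $\dim\mathbf S_0<2^{a+1}b$.

Assume $a\ge1$. The functions $G_0\to\mathbb R^d$ that take each of their values at least twice form a finite union of subspaces. These have codimension at least $2^{a-1}d\ge2^{a+1}b$. By general position, some equivariant map $\zeta:\mathbf S_0\to(\mathbb R^d)^{G_0}$ avoids them. If $a=0$, take $\zeta=0$ and omit the first function below.

At each point of $\mathbf S$, consider the functions
$$g\longmapsto\min_{g'\in G_0\setminus\{g\}}|\zeta(g)-\zeta(g')|,\qquad g\longmapsto|u_{ij}(g)|^2 .$$
They lie in $\mathbb C[\Gamma_a]$ and $\mathbb C[A_{i,j-1}]$ respectively. Subtracting their means defines a $G$-map $\mathbf S\to\Theta$. On its compact zero set $\mathbf S'$, these functions are constant. None of them is identically zero. So on $\mathbf S'$ the function $\zeta$ is injective on $G_0$, and every $u_{ij}$ is nowhere zero.

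There are $n$ pairs $(i,g)$ with $g\in G/A_{i,m_i}^\perp$. Fix a unit vector $\mathbf e$. To the pair $(i,g)$ attach the point
$$p_{i,g}=\zeta(g)+\eta\,i\,\mathbf e+\sum_{j=1}^{m_i}\eta^{j+1}u_{ij}(g)$$
and the vector $\sigma(g)w_i(g)$. Both depend only on the coset of $g$, and the vectors are not all zero.

For sufficiently small $\eta>0$, these points are distinct everywhere on $\mathbf S'$. Pairs with different images in $G_0$ are separated by the first term. Otherwise, pairs with different $i$ are separated by the second term. In the remaining case, take the first $j$ with $\chi_{ij}(g)\ne\chi_{ij}(g')$. All earlier terms agree, and $u_{ij}(g')=-u_{ij}(g)\ne0$.

An element of $G$ permutes the pairs and multiplies all the vectors by its $\sigma$-value. So $\Phi$ gives a nowhere zero $G$-map $\mathbf S'\to\mathbb R^N\otimes\sigma$.

The real vector bundle over $\mathbf S_0/G_0$ associated with $\mathbb C[\Gamma_a]^{QK}$ has rank $2^{a+1}QK\ge N+\dim\mathbf S_0$. It therefore has $N$ everywhere independent sections. These convert the preceding map into a nowhere zero $G$-map $\mathbf S'\to\mathbb C[\sigma+\Gamma_a]^{QK}$.

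Extend this map to $\mathbf S$ by Tietze's theorem and averaging, and pair it with the map to $\Theta$. The result has no zero, contradicting (6). This proves (7).

**Step 4: arbitrary $d$.** Fix a large integer $\delta_0$. For large $d$, choose a power of two $Q$ with $\delta_0\le d/(2Q)<2\delta_0$, and put $\delta=\lfloor d/(2Q)\rfloor$. Only finitely many values of $\delta$ occur. So $b$ is bounded, and $Q$ satisfies the requirement of Step 2 once $d$ is large, independently of $a$.

Since $2Q(\delta-1)\ge(1-2/\delta_0)d$, inequality (7) and monotonicity give
$$\iota(d,2^an_0)\ge2^a\big((2n_0-r)(1-2/\delta_0)d-2b\big).$$
The proposition follows. ∎

*Proof of Theorem 1.* Fix $L\ge1$ and $0<\varepsilon<1$. Take $d$ large enough for Proposition 7 to apply to every $n_0<2^{L+1}$.

For $n<2^{L+1}$, the case $a=0$ gives $\iota(d,n)\ge(2n-\alpha(n)-\varepsilon)d$. For larger $n$, choose $a$ so that $n_0=\lfloor n/2^a\rfloor$ lies in $[2^L,2^{L+1})$. Then
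$$\iota(d,n)\ge\iota(d,2^an_0)\ge\big(2n-2^a(L+4)\big)d\ge2nd\Big(1-\frac{L+4}{2^{L+1}}\Big).$$
Since $L$ and $\varepsilon$ are arbitrary, there is a sequence $\varepsilon_d\to0$ with
$$\iota(d,n)\ge(1-\varepsilon_d)(2n-\alpha(n))d\qquad\text{for all }n.$$
It remains to construct $\Phi$ in each case.

If $f$ is $n$-skew, take $\Phi(p,v)=\sum_i df_{p_i}(v_i)$.

If $h$ is a continuous injection on $n$-point subsets, take
$$\Phi(p,v)=h(p+sv)-h(p-sv),\qquad s=\frac{\min\{1,\ \min_{i\ne j}|p_i-p_j|\}}{3|v|}.$$
The two arguments of $h$ are different $n$-point subsets, so $\Phi$ is nowhere zero. This proves (b).

Finally, let $f$ be $k$-regular with $k\ge2$, and put $n=\lfloor k/2\rfloor$. Then $h(p)=\sum_i f(p_i)$ is injective on $n$-point subsets. Since $2n-\alpha(n)=k-\alpha(k)$, part (a) follows from (b). ∎

## References

[As] L. Astey, Geometric dimension of bundles over real projective spaces, *Quart. J. Math.* 31 (1980).

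[BCCLZ] P. Blagojević, F. Cohen, M. Crabb, W. Lück, G. Ziegler, *Equivariant cohomology of configuration spaces mod 2: the state of the art*, arXiv:2004.12350.

[BFHZ] P. Blagojević, F. Frick, A. Haase, G. Ziegler, Topology of the Grünbaum–Hadwiger–Ramos hyperplane mass partition problem, *Trans. AMS* 370 (2018).

[BFZ] P. Blagojević, F. Frick, G. Ziegler, Tverberg plus constraints, *Bull. LMS* 46 (2014).

[BJJM] J. Buczyński, T. Januszkiewicz, J. Jelisiejew, M. Michałek, Constructions of $k$-regular maps using finite local schemes, *JEMS* 21 (2019).

[BLZ] P. Blagojević, W. Lück, G. Ziegler, On highly regular embeddings, *Trans. AMS* 368 (2016).

[BRS] V. Boltyanskii, S. Ryshkov, Yu. Shashkin, On $k$-regular imbeddings and their application to the theory of approximation of functions, *Uspekhi Mat. Nauk* 15 (1960).

[Ch] M. Chisholm, $k$-regular mappings of $2^n$-dimensional Euclidean space, *Proc. AMS* 74 (1979).

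[CH] F. Cohen, D. Handel, $k$-regular embeddings of the plane, *Proc. AMS* 72 (1978).

[Da] D. Davis, A strong non-immersion theorem for real projective spaces, *Ann. of Math.* 120 (1984).

[DK] J. Duistermaat, W. van der Kallen, Constant terms in powers of a Laurent polynomial, *Indag. Math.* 9 (1998).

[DP] C. De Concini, C. Procesi, Wonderful models of subspace arrangements, *Selecta Math.* 1 (1995).

[Dr] V. Drinfeld, Elliptic modules, *Mat. Sbornik* 94 (1974).

[EV] H. Esnault, E. Viehweg, Logarithmic de Rham complexes and vanishing theorems, *Invent. Math.* 86 (1986).

[Fr] F. Frick, Counterexamples to the Ramos conjecture for two hyperplanes, arXiv:2609.26723.

[GH] P. Goerss, M. Hopkins, Moduli spaces of commutative ring spectra, in *Structured Ring Spectra*, Cambridge, 2004.

[GS] J. Greenlees, N. Strickland, Varieties and local cohomology for chromatic group cohomology rings, *Topology* 38 (1999).

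[Il] L. Illusie, Complexe de de Rham–Witt et cohomologie cristalline, *Ann. Sci. ENS* 12 (1979).

[Lu] J. Lubin, Finite subgroups and isogenies of one-parameter formal Lie groups, *Ann. of Math.* 85 (1967).

[MVZ] P. Mani-Levitska, S. Vrećica, R. Živaljević, Topology and combinatorics of partitions of masses by hyperplanes, *Adv. Math.* 207 (2006).

[Ra] E. Ramos, Equipartition of mass distributions by hyperplanes, *Discrete Comput. Geom.* 15 (1996).

[SNS] A. Syed, A. Nambiar, J. Siegel, Embedding dimension lower bounds for universality of Deep Sets and Janossy pooling, arXiv:2605.08377.

[So] P. Soberón, Four hyperplanes do not always equipartition a mass in $\mathbb R^4$, arXiv:2608.23312.

[Sto] G. Stojanovic, Embeddings with multiple regularity, *Geom. Dedicata* 123 (2006).

[Str] N. Strickland, Finite subgroups of formal groups, *J. Pure Appl. Algebra* 121 (1997).
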